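\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}
\newcommand{\ra}{\rightarrow}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\lu}{\lambda_u}
\newcommand{\lc}{\lambda_c}
\newcommand{\ls}{|L|}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
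\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\numberwithin{equation}{section}

\begin{document}
\title{Traces on Quot schemes and Strange Duality on arbitrary rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{flushleft}\textbf{Abstract:}
Let $X$ be any smooth complex projective rational surface, and let $L$ be the class of a smooth connected curve with $L^2>0$ and $K_X.L<0$. We prove Le Potier's Strange Duality between the moduli space of rank $2$ sheaves with $c_1=0$, $c_2=n$ and the main component of the moduli space of one-dimensional sheaves of class $(0,L,\chi=0)$, for every $n\geq2$ and in every genus. We need one inequality on the curves of positive canonical degree. It is empty when $-K_X$ is nef, and on any $X$ it holds for all large multiples of an ample class, independently of $n$. In rank $r\geq3$ we prove the duality for $n$ above an explicit bound linear in $r$. The inverse of the duality map comes from the Grothendieck trace on a derived Quot scheme, which need not be finite or reduced.
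\end{flushleft}

\section{Introduction}
Le Potier's Strange Duality conjecture predicts that determinant line bundles on two quite different moduli spaces of sheaves have dual spaces of sections. Let $X$ be a smooth projective variety with a polarization $H$, and let $u,c$ be classes in its Grothendieck group with $\chi(u\otimes c)=0$. The moduli spaces $M_X^H(u)$ and $M_X^H(c)$ of semistable sheaves carry determinant line bundles $\lc$ and $\lu$. In good cases the pairs $(E,F)$ with $h^0(E\otimes F)\neq0$ are cut out by a section of $\lu\boxtimes\lc$, and this section gives a linear map
\begin{equation}\label{sdm}
D:H^0(M_X^H(u),\lc)^{\vee}\ra H^0(M_X^H(c),\lu).
\end{equation}
On curves $D$ is an isomorphism, by Belkale \cite{bel} and Marian--Oprea \cite{mo}.

On a rational surface, the basic case is the one studied by Danila \cite{dan} and Yuan \cite{y1}:
\[u=(0,L,\chi(u)=0),\qquad c=c^r_n=r[\mo_X]-n[\mo_{pt}].\]
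The left side of (\ref{sdm}) then comes from theta functions of level $r$ on the Jacobians of the curves in $\ls$. For $r=2$ the right side is the space of sections of Donaldson's line bundle.

Earlier work concerns mainly $\mathbb{P}^2$ and the Hirzebruch surfaces, and takes either the genus $g$ of the curves in $\ls$ or the number $n$ to be small. Curves of low genus are treated in \cite{dan,abe,y1,gy}. The case $r=n=2$ is proved by Yuan on $\mathbb{P}^2$ \cite{y2} and for most ample $L$ on Hirzebruch surfaces \cite{y3}, and the case $r=n$ on $\mathbb{P}^2$ in \cite{y4}.

In this paper $X$ is an arbitrary rational surface, with canonical class $K$. Its Picard number is not bounded, and $-K$ need not be effective. We take a smooth connected curve of class $L$ with $L^2>0$ and $K.L<0$, and we ask that $(L-rK).\Gamma\geq2$ for the integral curves $\Gamma$ with $K.\Gamma>0$. In this generality we do not know that $M_X^H(u)$ is irreducible, so we use the component which contains the line bundles on smooth curves. When $-K$ is nef, the condition on $\Gamma$ is empty and this component is the whole space.

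For $r=2$ we prove that $D$ is an isomorphism for all $n\geq2$ and all $H$ with $K.H<0$ (Theorem \ref{two}). For $r\geq3$ we prove it when $n$ exceeds an explicit bound and $H$ is close to $L$ (Theorem \ref{high}). On $\mathbb{P}^2$, for curves of degree at least $3$, the bound reads $n\geq(r-2)g+2$. We do not settle the case of $r\geq3$ and smaller $n$.

The starting point is the idea of \cite{bel,mo}, carried over to surfaces by Bertram--Goller--Johnson \cite{bgj}. If a sheaf $V$ has a finite reduced Quot scheme of sequences $0\ra E_i\ra V\ra F_i\ra0$ with classes $c$ and $u$, then the theta sections of the $E_i$ are linearly independent. To deduce the duality in that way, one has to prove transversality, count the points, and compute both dimensions in (\ref{sdm}).

We avoid these three steps. With its derived structure, the Quot scheme has dualizing sheaf $\lu\boxtimes\lc$. So the Grothendieck trace pairs the two spaces of sections. We show that the pairing does not change when $V$ moves, and that pairing with a theta section is evaluation at a point. This proves that theta sections span on both sides. The work lies in extending sections to the unstable sheaves which occur in the Quot scheme. For this we use Halpern-Leistner's quantization theorem. In rank $2$ its numerical hypothesis follows from Clifford's theorem on a curve in $\ls$.

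Section 2 collects the facts on derived stacks that we need. Section 3 introduces the determinant line bundles and the theta sections. In Section 4 we state the theorems, treat the two sides in turn, construct the pairing, and finally vary the polarization. The Appendix contains a dimension estimate and a connectedness lemma.

\section{Preliminaries}
From now on $X$ is a smooth complex projective rational surface and $H$ is an ample divisor. The classes $u$ and $c=c^r_n$ are as above, with $r\geq2$ and $n\geq0$. Semistable means Gieseker semistable. We refer to \cite{hl} for boundedness, Harder--Narasimhan filtrations and the Bogomolov inequality. We write $\chi(A,B)=\sum(-1)^i\dim\Ext^i(A,B)$.

The stack of coherent sheaves on $X$ has a natural derived structure, with tangent complex $\RHom(G,G)[1]$ at $G$ \cite{tv}. It is quasi-smooth of virtual dimension $-\chi(G,G)$. Open substacks carry this structure unless we say otherwise. An open substack whose dimension equals the virtual one is classical and a local complete intersection. It is smooth where $\Ext^2(G,G)=0$. Relative Quot schemes also have a derived structure, with relative tangent complex $\RHom(G',G'')$ at $0\ra G'\ra G\ra G''\ra0$.

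We use two general results. The first is Grothendieck duality. See \cite[\S6.4]{lur} for the trace and its base change, and \cite[Chapter 9, \S7]{gr} for the formula $p^!\mo\simeq\det\mathbb{L}_p$.

\begin{prop}\label{trace}
Let $p:\cQ\ra\cV$ be a projective quasi-smooth morphism of relative virtual dimension $0$ to an algebraic stack of finite type. There is a linear map
\[\Tr:H^0(\cQ,\det\mathbb{L}_p)\ra H^0(\cV,\mo).\]
The value of $\Tr(\omega)$ at a closed point is a sum over the connected components of the derived fiber, and each term is a linear function of the restriction of $\omega$ to that component. For a component isomorphic to $\operatorname{Spec}\mathbb{C}$, this linear function is nonzero.
\end{prop}

The second is Halpern-Leistner's quantization theorem for quasi-smooth stacks; see \cite[\S\S2--3]{hl2}, and \cite[\S\S2--3]{hl1} for quotient stacks. Recall that a $\Theta$-stratum in $\cX$ is a union of connected components of the stack of filtrations $\operatorname{Map}(\mathbb{A}^1/\mathbb{G}_m,\cX)$ which maps to $\cX$ by a closed immersion. Its center consists of the associated graded objects.

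\begin{prop}\label{quant}
Let $\cX$ be a quasi-compact quasi-smooth stack with affine diagonal, $\cS\subset\cX$ a $\Theta$-stratum, and $\lambda$ a line bundle. Normalize the $\mathbb{G}_m$-action on the center so that the conormal complex of $\cS$ has positive weights, and let $\eta$ be the weight of its determinant. If $\lambda$ has weight less than $\eta$ at every point of the center, then $R\Gamma(\cX,\lambda)\simeq R\Gamma(\cX-\cS,\lambda)$.
\end{prop}

We apply it to three filtrations. Order $\mathbb{Q}^2$ lexicographically and put
\[\delta_1(A)=\Big(c_1(A).H,\ \chi(A)-\frac{\rk A}{r}\chi(c)\Big),\]
\[\delta_2(A)=(0,\chi(A)),\qquad \delta_3(A)=(-c_1(A).H,\ \chi(A)).\]
We use $\delta=\delta_1$ for subsheaves of a torsion-free sheaf $G$ of class $c$. We use $\delta=\delta_2$ or $\delta_3$ for subsheaves of a sheaf $G$ of class $u$, which need not be pure.

Since $\delta$ is additive, the subsheaves on which it is maximal are closed under sums and intersections. Let $G^+$ be the smallest of them, and put $G^-=G/G^+$. For $\delta_1$ and $\delta_2$, the sheaf $G^+$ is a term of the Harder--Narasimhan filtration, and it vanishes exactly when $G$ is semistable. For $\delta_3$ it is the zero-dimensional torsion. Nonzero quotients of $G^+$ have $\delta>0$, and subsheaves of $G^-$ have $\delta\leq0$. Hence $\Hom(G^+,G^-)=0$.

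\begin{lemma}\label{extend}
Let $\cX$ be a quasi-compact open substack of such sheaves, stable under $G\mapsto G^+\oplus G^-$, and let $\lambda$ be a line bundle on $\cX$. Let $w(G)$ be the weight with which the scalar automorphisms of $G^+$ act on the fiber of $\lambda$ at $G^+\oplus G^-$. Assume that
\begin{equation}\label{weight}
w(G)+\chi(G^+,G^-)<0\quad\text{whenever }G^+\neq0.
\end{equation}
Then restriction to the open substack $\{G^+=0\}$ is an isomorphism on $H^0(\lambda)$.
\end{lemma}
\begin{proof}
The sheaves $G^+$ have finitely many Hilbert polynomials, and the Hilbert polynomial determines $\delta$. Suppose that some $G^+$ is nonzero. Among the polynomials with the largest $\delta$, let $P$ be the smallest. A subsheaf of $G\in\cX$ with polynomial $P$ maximizes $\delta$, so it contains $G^+$. It equals $G^+$ by the minimality of $P$.

Let $\cS\ra\cX$ be the relative Quot scheme of such subsheaves. It is proper and injective on geometric points. It is unramified because $\Hom(G^+,G^-)=0$. So it is a closed immersion. As the graded sheaves lie in $\cX$, it is a $\Theta$-stratum.

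Its conormal complex at $G^+\oplus G^-$ is $\RHom(G^+,G^-)^{\vee}[-1]$, of weight $1$. Hence $\eta=-\chi(G^+,G^-)$, and Proposition \ref{quant} allows us to remove $\cS$. The complement satisfies the same hypotheses and has fewer polynomials, so we conclude by induction.
\end{proof}

\section{Determinant line bundles and theta sections}
Let $\cU$ be a quasi-compact open substack of torsion-free sheaves of class $c$, and let $\cC$ be a quasi-compact open substack of sheaves of class $u$. Let $\me$ and $\mf$ be the universal sheaves. On $\cU\times\cC$ we have the perfect complex $R=\RHom_X(\me,\mf)$, of rank $0$.

\begin{lemma}\label{det}
1. $R$ is the fiber of a map $d:A\ra B$ of vector bundles of equal rank.

2. $(\det R)^{-1}\simeq\lu\boxtimes\lc$, where $\lu=\det\RHom(\me,u)^{-1}$ and $\lc=\det\RHom(c,\mf)^{-1}$.

3. The weights in Lemma \ref{extend} are $w(E)=-c_1(E^+).L$ for $\lu$, and $w(F)=-r\chi(F^+)$ for $\lc$.
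\end{lemma}
\begin{proof}
For $m\gg0$ the surjection $H^0(\me(mH))\otimes\mo_X(-mH)\ra\me$ gives a map from $R$ to the vector bundle $A=H^0(\me(mH))^{\vee}\otimes H^0(\mf(mH))$. At each closed point $(E,F)$, the space $\Hom(E,F)$ injects into the fiber of $A$. Also $\Ext^2(E,F)=\Hom(F,E\otimes K)^{\vee}=0$, because $E$ is torsion-free. So the cofiber $B$ is a vector bundle. This proves 1.

The surface $X$ has a full exceptional collection $(X_i)$ \cite{orl}. So $\me$ is an iterated extension of complexes $X_i\boxtimes P_i$, and $R$ is an iterated extension of the complexes $P_i^{\vee}\boxtimes Q_i$, where $Q_i=\RHom(X_i,\mf)$. Each $P_i$ or $Q_i$ is the cohomology of a universal sheaf tensored with a fixed complex on $X$. Resolving that complex by sufficiently positive bundles, we write $P_i$ and $Q_i$ as finite complexes of vector bundles. Hence
\[(\det R)^{-1}\simeq\Big(\bigotimes_i(\det P_i)^{\rk Q_i}\Big)\boxtimes\Big(\bigotimes_i(\det Q_i)^{-\rk P_i}\Big),\]
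which is 2. The weights in 3 are $\chi(E^+,u)$ and $-\chi(c,F^+)$, and Riemann--Roch gives their values.
\end{proof}

We put $\theta=\det d\in H^0(\cU\times\cC,\lu\boxtimes\lc)$. Then $\theta(E,F)\neq0$ if and only if $\RHom(E,F)=0$. By restriction we get sections $\theta_E\in H^0(\cC,\lc)$ and $\theta_F\in H^0(\cU,\lu)$. The next lemma needs no reducedness assumption.

\begin{lemma}\label{vanish}
Let $Q\ra\cU\times\cC$ be a map from a derived scheme of finite type. Assume that there is a homomorphism $\me_Q\ra\mf_Q$ which is nonzero over every closed point of $Q$. Then the pullback of $\theta$ to $Q$ is zero.
\end{lemma}
\begin{proof}
The homomorphism is a section of $R$. It gives a nowhere vanishing section $a$ of $A$, together with a homotopy $d\circ a\simeq0$. So $d$ factors through the vector bundle $A/\mo a$, which has smaller rank. The top exterior power of $d$ therefore factors through $0$.
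\end{proof}

Let $\cN_H$ be the stack of $H$-semistable sheaves of class $c$. If $K.H<0$ it is smooth, since $\Hom(E,E\otimes K)=0$. By $H^0(M_X^H(c),\lu)$ we mean $H^0(\cN_H,\lu)$. This is the usual space whenever $\lu$ descends to $M_X^H(c)$.

Let $\cJ$ be the stack of line bundles of Euler characteristic $0$ on smooth curves in $\ls$. Let $M\subset M_X^H(u)$ be the closure of its image, with the reduced structure. We call $M$ the \textbf{main component}. It does not depend on $H$. Taking Fitting supports gives a morphism $\pi:M\ra\ls$, and $\lc\simeq\Theta^r\otimes\pi^*\mo_{\ls}(n)$, where $\Theta$ is the theta bundle \cite[\S3]{y1}. The section $\theta$ defines
\begin{equation}\label{D}
D:H^0(M,\lc)^{\vee}\ra H^0(M_X^H(c),\lu).
\end{equation}

Le Potier uses $R\Gamma(E\otimes F)$ in place of $\RHom(E,F)$. By Serre duality the two sections differ by the involution $F\mapsto\mathcal{E}xt^1(F,K)$. This involution preserves $u$, semistability, $\cJ$ and $\lc$, so the two forms of the conjecture are equivalent.

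\section{Main results}
We consider two conditions on $L$.

\medskip
$(\mathbf{A})$ $L^2>0$, $K.L<0$, and $\ls$ contains a smooth connected curve $C$.

\smallskip
$(\mathbf{B}_r)$ $(L-rK).\Gamma\geq2$ for every integral curve $\Gamma$ such that $K.\Gamma>0$ and $L-2\Gamma$ is effective.
\medskip

Under $(\mathbf{A})$ the class $L$ is nef and big. Let $g$ be the genus of $C$. Since $L^2>2g-2$, we have $H^1(L|_C)=0$. Hence $l:=\dim\ls=L^2+1-g$.

\begin{thm}\label{two}
Let $X$ be a smooth projective rational surface, and let $L$ satisfy $(\mathbf{A})$ and $(\mathbf{B}_2)$. Then for every $n\geq2$ and every polarization $H$ with $K.H<0$, the map (\ref{D}) for $c=c^2_n$ is an isomorphism.
\end{thm}

For higher rank we put $g_+=\max\{g,1\}$ and $\kappa=(K.L)^2/L^2-K^2$. By the Hodge index theorem $\kappa\geq0$.

\begin{thm}\label{high}
Let $r\geq3$, let $L$ satisfy $(\mathbf{A})$ and $(\mathbf{B}_r)$, and let
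\begin{equation}\label{bound}
n>(r-2)g_++1+\frac{r\kappa}{8}.
\end{equation}
Let $H=mL+H_0$ with $H_0$ ample and $m\gg0$; if $L$ is ample, one can take $H=L$. Then the map (\ref{D}) for $c=c^r_n$ is an isomorphism.
\end{thm}

\begin{example}\label{nef}
Let $-K$ be nef. This covers all weak del Pezzo surfaces and all relatively minimal rational elliptic surfaces. Then $(\mathbf{B}_r)$ is empty, and $M=M_X^H(u)$ by Lemma \ref{integral} below. So rank $2$ Strange Duality holds for every $L$ satisfying $(\mathbf{A})$ and every $n\geq2$.
\end{example}

\begin{example}
Every rational surface has ample classes $L_0$ with $K.L_0<0$: if $X\neq\mathbb{P}^2$, add a large multiple of the fiber of a ruling to any ample class. Given such an $L_0$, let $k$ be so large that $kL_0$ is very ample and $(k-2)L_0-rK$ is nef. Then $L=kL_0$ satisfies $(\mathbf{A})$ and $(\mathbf{B}_r)$. The bound on $k$ does not involve $n$.
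\end{example}

\begin{coro}
In the situation of Theorem \ref{two}, the space $H^0(M_X^H(c^2_n),\lu)$ is spanned by the sections $\theta_F$, where $F$ runs over the line bundles of degree $g-1$ on smooth curves in $\ls$. Moreover
\[\sum_{n\geq2}h^0(M_X^H(c^2_n),\lu)\,t^n=\frac{P(t)}{(1-t)^{l+1}},\]
where $P$ is a polynomial independent of $H$, and $P(1)=2^g$.
\end{coro}
\begin{proof}
Evaluations at points of $\cJ$ span $H^0(M,\lc)^{\vee}$, which gives the first statement. The coefficient of $t^n$ is $h^0(\ls,\pi_*\Theta^2\otimes\mo_{\ls}(n))$, and $\pi_*\Theta^2$ is a coherent sheaf of rank $2^g$. This gives the second.
\end{proof}

This shape of the series may be compared with G\"ottsche's computations and conjectures for the Euler characteristics \cite{got}. In the rest of the section we assume $(\mathbf{A})$ and $(\mathbf{B}_r)$.

\subsection{Sections on the one-dimensional side}
Fix an integer $k\geq0$. Let $\cC_k$ be the stack of all sheaves $F$ of class $u$, pure or not, such that $\chi(F')\leq k$ for every subsheaf $F'$. It is open and quasi-compact.

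Let $\cC\subset\cC_k$ be the open substack of sheaves which are generated by $r$ elements at the generic point of each component of their support. Every quotient of class $u$ of a torsion-free sheaf of rank $r$ satisfies this condition on generators. The stack $\cJ$ is open in $\cC$. It is smooth and irreducible, of dimension $l+g-1=L^2$.

\begin{prop}\label{uside}
The restriction $H^0(\cC,\lc)\ra H^0(\cJ,\lc)$ is injective, and its image contains $H^0(M,\lc)$.
\end{prop}

We first need a dimension count. Let $\ls^{\circ}$ be the set of curves having no multiple component $\Gamma$ with $K.\Gamma>0$. It is open: its complement is the union of the images of $|Y|\times|L-2Y|$ for finitely many classes $Y$ with $K.Y>0$. Let $\cC^{\circ}\subset\cC_k$ be the preimage of $\ls^{\circ}$. Let $\cP\subset\cC$ and $\cP^{\circ}\subset\cC^{\circ}$ be the open substacks of pure sheaves.

\begin{lemma}\label{integral}
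The stacks $\cP$ and $\cP^{\circ}$ are classical, integral and local complete intersections. The complement of $\cP\cap\cP^{\circ}$ in $\cP$ has codimension at least $2$.
\end{lemma}
\begin{proof}
Let $F$ be pure with Fitting support $Z=\sum n_\Gamma\Gamma$. At the generic point of $\Gamma$, it is a direct sum of cyclic modules of lengths $a_1(\Gamma)\geq a_2(\Gamma)\geq\cdots$, with sum $n_\Gamma$. Put $Y_j=\sum a_j(\Gamma)\Gamma$. For fixed $Z$ there are finitely many such sequences $(Y_j)$. By Lemma A in the Appendix, the sheaves with a given sequence form a family of dimension at most
\begin{equation}\label{excess}
g-1+\sum_j(j-1)K.Y_j.
\end{equation}
If $Z\in\ls^{\circ}$, this is at most $g-1$. So $\cP^{\circ}-\cJ$ has dimension at most $L^2-1$.

Now let $F\in\cP$ with $Z\notin\ls^{\circ}$, and put
\[W=\sum_{K.\Gamma>0}(n_\Gamma-1)\Gamma\neq0.\]
Let $\rho$ be the number of nonzero $a_j(\Gamma)$, so that $\rho\leq\min\{r,n_\Gamma\}$. Since the $a_j(\Gamma)$ decrease,
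\[\sum_j(j-1)a_j(\Gamma)\leq\frac{(\rho-1)n_\Gamma}2\leq\frac{r(n_\Gamma-1)}2.\]
So the sum in (\ref{excess}) is at most $rK.W/2$. By $(\mathbf{B}_r)$ this is at most $L.W/2-1$.

The curve $Z-W$ has the same components as $Z$, so it determines $Z$ up to finitely many choices. Thus, for a fixed class of $W$, the curves $Z$ form a family of dimension at most $\dim|L-W|$. The space $H^0(L-W)$ injects into $H^0(C,(L-W)|_C)$, and this line bundle has degree $e=L^2-L.W\geq0$. By Clifford's theorem and Riemann--Roch, $\dim|L-W|\leq\max\{e/2,\,e-g\}$. Adding up, the sheaves in question form a family of dimension at most
\[\max\Big\{L^2-1+\frac{K.L}2,\ \ L^2-2-\frac{L.W}2\Big\}<L^2-1.\]
So $\cP-\cP^{\circ}$ has dimension at most $L^2-2$.

Both stacks therefore have dimension $L^2$, which is the virtual dimension. So they are classical and local complete intersections. The smooth irreducible stack $\cJ$ is dense in both, hence both are integral.
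\end{proof}

\begin{proof}[Proof of Proposition \ref{uside}]
We check (\ref{weight}) for $\delta_2$ and $\delta_3$. If $F^+\neq0$, then $\chi(F^+)>0$, so $w(F)<0$. Let $L^{\pm}=c_1(F^{\pm})$. These are effective or zero, and $\chi(F^+,F^-)=-L^+.L^-$. A nef and big divisor is numerically connected, so $L^+.L^-\geq0$. Hence (\ref{weight}) holds.

The stack $\cC$ is stable under $F\mapsto F^+\oplus F^-$ for $\delta_3$. So Lemma \ref{extend} gives $H^0(\cC,\lc)=H^0(\cP,\lc)$. This space injects into $H^0(\cJ,\lc)$, because $\cP$ is integral.

Let $s\in H^0(M,\lc)$. The semistable locus of $\cC^{\circ}$ is open in $\cP^{\circ}$, so it is integral and maps to $M$. We pull back $s$ to it. The stack $\cC^{\circ}$ is stable under $F\mapsto F^+\oplus F^-$ for $\delta_2$, so $s$ extends to $\cC^{\circ}$ by Lemma \ref{extend}. We restrict this extension to $\cP\cap\cP^{\circ}$. By Lemma \ref{integral}, the stack $\cP$ is Cohen--Macaulay and the complement has codimension at least $2$. So $s$ extends to $\cP$, and hence to $\cC$.
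\end{proof}

\subsection{Sections on the side of positive rank}
In this subsection and the next, either $r=2$ and $n\geq2$, or $r\geq3$ and (\ref{bound}) holds. We take $H=mL+H_0$ with $m\gg0$, so that $K.H<0$, and we write $\cN=\cN_H$.

Let $\cU$ be the stack of torsion-free sheaves $E$ of class $c$ such that
\begin{equation}\label{slope}
c_1(G).H\leq L.H\quad\text{for every subsheaf }G\subset E.
\end{equation}
This condition depends only on the Harder--Narasimhan polygon of $E$. So $\cU$ is open and quasi-compact, contains $\cN$, and is stable under $E\mapsto E^+\oplus E^-$.

\begin{prop}\label{cside}
The restriction $H^0(\cU,\lu)\ra H^0(\cN,\lu)$ is an isomorphism.
\end{prop}

Let $E\in\cU$ be unstable and put $\xi=c_1(E^+)$. By Lemmas \ref{extend} and \ref{det}, it is enough to prove
\begin{equation}\label{goal}
\chi(E^+,E^-)<\xi.L.
\end{equation}
Let $E_i$ be the Harder--Narasimhan factors of $E$, with ranks $r_i$ and first Chern classes $\xi_i$.

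\begin{lemma}\label{limit}
For $m\gg0$ and every unstable $E\in\cU$, the factors of $E^+$ have $\xi_i.L\geq0$, those of $E^-$ have $\xi_i.L\leq0$, and $0\leq\xi.L\leq L^2$.
\end{lemma}
\begin{proof}
By definition $\xi_i.H\geq0$ for the factors of $E^+$, $\xi_i.H\leq0$ for those of $E^-$, and $(L-\xi).H\geq0$. If $H$ is proportional to $L$ we are done. In general it is enough to show that the $\xi_i$ lie in a finite set independent of $m$.

The class $h=H/m$ lies on the segment from $L$ to $L+H_0$, on which the self-intersection is positive. By (\ref{slope}) and $\sum\xi_i=0$, we have $|\xi_i.h|\leq L.h$. So the Hodge index theorem bounds each $\xi_i^2$ from above. The Bogomolov inequality gives $\sum\xi_i^2/r_i\geq-2n$, so each $\xi_i^2$ is also bounded from below. The form $x\mapsto2(x.h)^2/h^2-x^2$ is positive definite, uniformly for $h$ on the segment. It is bounded on the $\xi_i$, and finiteness follows.
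\end{proof}

\begin{proof}[Proof of Proposition \ref{cside} for $r=2$]
We have $E^+=I_Z(\xi)$ and $E^-=I_{Z'}(-\xi)$, where $Z$ and $Z'$ are finite subschemes of total length $n+\xi^2$. By Riemann--Roch,
\begin{equation}\label{rr}
\chi(E^+,E^-)=\xi^2+\xi.K+1-n=2\chi(K+\xi)-1-n.
\end{equation}
If $\xi=0$, this is $1-n<0$, and (\ref{goal}) holds.

Let $\xi\neq0$. Since $\xi.H\geq0$, we have $h^2(K+\xi)=h^0(-\xi)=0$. By Lemma \ref{limit}, $(K+\xi-L).L\leq K.L<0$, so $h^0(K+\xi-L)=0$. Therefore
\[\chi(K+\xi)\leq h^0(K+\xi)\leq h^0(C,(K+\xi)|_C).\]
If the last number is $0$, then (\ref{rr}) is negative and (\ref{goal}) holds. Otherwise the degree $K.L+\xi.L$ lies between $0$ and $K.L+L^2=2g-2$. Clifford's theorem gives $2h^0(C,(K+\xi)|_C)\leq K.L+\xi.L+2$. Hence
\[\chi(E^+,E^-)\leq\xi.L+K.L+1-n<\xi.L.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{cside} for $r\geq3$]
Let $r^{\pm}=\rk E^{\pm}$, $x=\chi(E^+,\mo_X)$ and $y=\chi(E^-)$. Riemann--Roch gives
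\begin{equation}\label{xy}
x+y=r+\xi.K-n,\qquad\chi(E^+,E^-)=r^-x+r^+y-r^+r^-+\xi^2.
\end{equation}
The intersection form is negative definite on $L^{\perp}$, and the projection of $K$ to $L^{\perp}$ has square $-\kappa$. Let $\Delta$ be a class with $\Delta.L=\tau L^2$, and let $\rho>0$. Completing the square in $L^{\perp}$, we get
\begin{equation}\label{hodge}
\rho\,\Delta.K+\Delta^2\leq\rho\tau K.L+\tau^2L^2+\frac{\rho^2\kappa}4.
\end{equation}

Put $t=\xi.L/L^2\in[0,1]$. For the factors of $E^+$, write $\xi_i.L=\tau_iL^2$. Then $\tau_i\geq0$ and $\sum\tau_i=t$. The Bogomolov inequality and (\ref{hodge}) give
\[x\leq\sum\Big(r_i+\frac{r_i\,\xi_i.K+\xi_i^2}{2r_i}\Big)\leq r^+\Big(1+\frac\kappa8\Big)+\frac{tK.L+t^2L^2}2.\]
The last fraction is convex in $t$, with values $0$ and $g-1$ at the endpoints. So $x\leq r^+(1+\kappa/8)+g_+-1$. The same argument with the classes $-\xi_i$ for the factors of $E^-$ gives $y\leq r^-(1+\kappa/8)+g_+-1$.

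Let $a\leq b$ be the two ranks $r^{\pm}$. Then $r^-x+r^+y$ equals $a(x+y)+(b-a)x$ if $a=r^+$, and $a(x+y)+(b-a)y$ if $a=r^-$. By (\ref{hodge}), $a\,\xi.K+\xi^2\leq\xi.L+a^2\kappa/4$. Substituting in (\ref{xy}), we obtain
\begin{align*}
\chi(E^+,E^-)-\xi.L&\leq a\Big(b+\frac{r\kappa}8-n\Big)+(b-a)(g_+-1)\\
&\leq a\Big((r-2)g_++1+\frac{r\kappa}8-n\Big).
\end{align*}
This is negative by (\ref{bound}).
\end{proof}

\begin{coro}\label{nonzero}
The stack $\cN$ is nonempty and irreducible, and $\theta$ is not identically zero on $\cN\times\cJ$.
\end{coro}
\begin{proof}
Take $F\in\cJ$ with $H^0(F)=0$, and a subscheme $Z$ of length $n$ disjoint from its support. The sheaf $I_Z\oplus\mo_X^{\oplus r-1}$ lies in $\cU$, and $\theta_F$ does not vanish there. By Proposition \ref{cside}, the restriction of $\theta_F$ to $\cN$ is nonzero. The stack $\cN$ is smooth, and it is connected by Lemma B in the Appendix.
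\end{proof}

\subsection{The trace pairing}
Let $\cV$ be the classical stack of torsion-free sheaves $V$ of class $c+u$ which satisfy (\ref{slope}). It is of finite type. Let $p:\cQ\ra\cV$ be the derived relative Quot scheme of sequences
\begin{equation}\label{seq}
0\ra E\ra V\ra F\ra0,\qquad[E]=c,\quad[F]=u.
\end{equation}
Every such $E$ lies in $\cU$. We choose the integer $k$ of Subsection 4.1 so large that every such $F$ lies in $\cC$. This gives a map $\cQ\ra\cU\times\cC$.

The relative tangent complex of $p$ is the pullback of $R$. By Lemma \ref{det}, the morphism $p$ is quasi-smooth of relative virtual dimension $0$, and $\det\mathbb{L}_p$ is the pullback of $\lu\boxtimes\lc$. Put
\[S=H^0(\cC,\lc),\qquad T=H^0(\cU,\lu).\]
For $s\in S$ and $t\in T$, let $\langle t,s\rangle_V$ be the value at $V$ of the function $\Tr(t\boxtimes s)$ of Proposition \ref{trace}.

\begin{lemma}\label{const}
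Every regular function $\varphi$ on $\cV$ takes finitely many values.
\end{lemma}
\begin{proof}
A sheaf $V\in\cV$ degenerates over $\mathbb{A}^1$ to the direct sum of its Harder--Narasimhan factors. This sum lies in $\cV$, and all other fibers of the degeneration are isomorphic to $V$. So $\varphi$ has the same value at $V$ and at the sum.

Only finitely many Harder--Narasimhan types $(v_1,\ldots,v_j)$ occur. For each of them, the direct sum maps the product of the stacks of semistable sheaves of classes $v_i$ to $\cV$. The pullback of $\varphi$ descends to the projective scheme $\prod M_X^H(v_i)$, so it takes finitely many values.
\end{proof}

\begin{lemma}\label{ext}
Let $(E,F)\in\cN\times\cJ$ with $\theta(E,F)\neq0$. Then $\Ext^1(F,E)\neq0$, and every nonsplit extension (\ref{seq}) has $V\in\cV$.
\end{lemma}
\begin{proof}
The first statement holds because $\chi(F,E)=rK.L<0$.

Since $\RHom(E,F)=0$, the finitely supported sheaf $\mathcal{E}xt^1(E,F)$ vanishes. By Nakayama's lemma applied to a minimal resolution, $E$ is locally free along the support of $F$. Suppose that $V$ has a torsion subsheaf $F'\neq0$. It embeds in $F$, and $F/F'$ has finite length because $F$ is a line bundle on an integral curve. The extension splits over $F'$, so its class comes from $\Ext^1(F/F',E)=0$. This is a contradiction, so $V$ is torsion-free.

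For $G\subset V$, we have $c_1(G\cap E).H\leq0$ by semistability, and $G/(G\cap E)\subset F$. Hence (\ref{slope}) holds.
\end{proof}

\begin{lemma}\label{eval}
Let $E,F,V$ be as in Lemma \ref{ext}. For $s\in S$ and $t\in T$,
\[\langle\theta_F,s\rangle_V=0\iff s(F)=0,\qquad\langle t,\theta_E\rangle_V=0\iff t(E)=0.\]
\end{lemma}
\begin{proof}
The sequence (\ref{seq}) is a point $q$ of the derived fiber $\cQ_V$. The tangent complex at $q$ is $\RHom(E,F)=0$. So $q$ is a connected component isomorphic to $\operatorname{Spec}\mathbb{C}$. Let $Q'$ be the union of the other components, with universal subsheaf $\me'$ and universal quotient $\mf'$.

Let $E'\subset V$ be a closed point of $Q'$. The subsheaves $E$ and $E'$ are distinct and have the same class, so neither contains the other. Therefore the two composites
\[\me'\ra V\ra F,\qquad E\ra V\ra\mf'\]
are nonzero over every closed point of $Q'$. By Lemma \ref{vanish}, both $\theta_F$ and $\theta_E$ pull back to zero on $Q'$.

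So only $q$ contributes to the two traces. By Proposition \ref{trace}, they are nonzero multiples of $\theta(E,F)s(F)$ and of $t(E)\theta(E,F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}, and of Theorem \ref{two} for $H=mL+H_0$]
By Corollary \ref{nonzero}, there is a dense open substack $O\subset\cN\times\cJ$ on which $\theta$ does not vanish and the groups $\Ext^i(F,E)$ have constant dimension. The groups $\Ext^1(F,E)$ form a vector bundle of positive rank on $O$. The complement of its zero section is irreducible, and it maps to $\cV$ by Lemma \ref{ext}. By Lemma \ref{const}, all sheaves $V$ in this family give one and the same pairing $\langle\ ,\ \rangle$ on $T\times S$.

Let $S_0\subset S$ be the span of the $\theta_E$ with $E\in\cN$. Let $T_0\subset T$ be the span of the $\theta_F$ with $F\in\cJ$. By Propositions \ref{uside} and \ref{cside}, elements of $S$ and $T$ are determined by their values at the closed points of $\cJ$ and $\cN$. So $\dim S_0$ and $\dim T_0$ both equal the rank of the matrix $(\theta(E,F))_{E\in\cN,F\in\cJ}$. This is the rank of $D$, and it is finite.

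Let $s\in S$ be orthogonal to $T_0$. By Lemma \ref{eval}, it vanishes on the image of $O$ in $\cJ$. This image is dense, so $s=0$. Thus $S$ injects into $T_0^{\vee}$. In the same way $T$ injects into $S_0^{\vee}$. Comparing dimensions, we get $S=S_0$ and $T=T_0$.

Inside $H^0(\cJ,\lc)$ we have $S_0\subset H^0(M,\lc)\subset S$, by Proposition \ref{uside}. So the source and the target of $D$ both have dimension equal to the rank of $D$, and $D$ is an isomorphism.
\end{proof}

\begin{rem}
The bound (\ref{bound}) is used only for (\ref{goal}). In higher rank this inequality can fail on $\cU$ when $n$ is small, and Lemma \ref{extend} then does not apply. We also make no claim about higher cohomology, or about the Euler characteristics of the two line bundles.
\end{rem}

\subsection{Change of polarization in rank two}
\begin{proof}[End of the proof of Theorem \ref{two}]
Let $H$ and $H'$ be polarizations with $K.H<0$ and $K.H'<0$. We claim that $\cN_H-\cN_{H'}$ has codimension at least $n+1$ in $\cN_H$.

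A sheaf $E$ in this locus has a saturated subsheaf $E'=I_Z(\xi)$ which destabilizes it for $H'$ but not for $H$. Then $\xi.H'\geq0\geq\xi.H$. Also $\xi\neq0$, since for $\xi=0$ the destabilizing condition does not depend on the polarization. Put $E''=E/E'$.

Since $(K-2\xi).H'<0$, we have $\Ext^2(E'',E')=\Hom(E',E''\otimes K)^{\vee}=0$. So the stack of such extensions has dimension
\[-\chi(E',E')-\chi(E'',E'')-\chi(E'',E')=\dim\cN_H+\chi(E',E'').\]
Moreover $h^0(K+\xi)=0$ because $(K+\xi).H<0$, and $h^2(K+\xi)=h^0(-\xi)=0$ because $\xi\neq0$ and $\xi.H'\geq0$. Formula (\ref{rr}) then gives $\chi(E',E'')\leq-1-n$. This proves the claim.

The same holds with $H$ and $H'$ exchanged, and both stacks are smooth. So restriction to $\cN_H\cap\cN_{H'}$ identifies $H^0(\cN_H,\lu)$ with $H^0(\cN_{H'},\lu)$, compatibly with the sections $\theta_F$. Taking $H'=mL+H_0$ finishes the proof.
\end{proof}

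\section*{Appendix.}
\subsection*{A.}
Yuan \cite{y5} bounds the dimension of the stack of pure sheaves on a multiple of an integral curve. We need a bound for each generic module structure, and we prove it directly.

\begin{lemA}
Let $Y_1\geq\cdots\geq Y_\rho$ be effective divisors with sum $Z\in\ls$, and let $G=\bigoplus\mo_{Y_j}$. The pure sheaves of class $u$ with Fitting support $Z$ which are isomorphic to $G$ at the generic points of $Z$ form a substack of dimension at most $g-1+\sum_j(j-1)K.Y_j$.
\end{lemA}
\begin{proof}
Each such $F$ embeds in $G'=G(mH)$ for some $m$, with a cokernel $T$ of finite length. There are countably many choices of $m$ and of the number $h=\dim\Hom(G',T)$, so we may fix them.

The variety of pairs of commuting nilpotent $k\times k$ matrices has dimension $k^2-1$ \cite{bar}. So the sheaves of length $k>0$ supported at a fixed point form a stack of dimension $-1$. Hence the finite length sheaves supported on the curve $Z$ form a stack of dimension at most $0$. The quotients $G'\ra T$ with the given $h$ therefore form a scheme of dimension at most $h$.

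We now bound the fibers of the map from this scheme to the stack of kernels. The sheaf $\mathcal{E}xt^1(\mo_{Y_i},\mo_{Y_j})$ is a line bundle on the smaller of $Y_i$ and $Y_j$. So $\mathcal{E}xt^1(G',G')$ is pure, and we have an exact sequence
\[0\ra\mathcal{E}nd(G)\ra\mathcal{H}om(F,G')\ra\mathcal{E}xt^1(T,G')\ra0.\]
Since $\Hom(T,G')=0$ and $\chi(T,G')=0$, the last term has length $\dim\Ext^2(T,G')=h$. Thus $\chi(\mathcal{H}om(F,G'))=\chi(\mathcal{E}nd(G))+h$. In particular $h$ does not depend on the embedding of $F$. The embeddings form a nonempty open subset of $\Hom(F,G')$, of dimension at least $\chi(\mathcal{E}nd(G))+h$. So the kernels form a stack of dimension at most $-\chi(\mathcal{E}nd(G))$.

For $i\leq j$ we have $\mathcal{H}om(\mo_{Y_i},\mo_{Y_j})=\mo_{Y_j}$ and $\mathcal{H}om(\mo_{Y_j},\mo_{Y_i})=\mo_{Y_j}(Y_j-Y_i)$. Therefore
\begin{align*}
-\chi(\mathcal{E}nd(G))&=\sum_j\frac{Y_j.(Y_j+K)}2+\sum_{i<j}(Y_i+K).Y_j\\
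&=g-1+\sum_j(j-1)K.Y_j.\qedhere
\end{align*}
\end{proof}

\subsection*{B.}
The following argument goes back to Mukai \cite{muk} and Ellingsrud--Str{\o}mme \cite{es}. We apply it to pairs, so that strictly semistable sheaves cause no difficulty.

\begin{lemB}
If $K.H<0$, then $\cN_H$ is connected or empty.
\end{lemB}
\begin{proof}
Fix $m\gg0$ and let $N=h^0(E(mH))$ for $E\in\cN_H$. Consider the pairs $(E,\sigma)$, where $E\in\cN_H$ and $\sigma:\mo_X(-mH)\ra E$ is nonzero and factors through no proper subsheaf with the same reduced Hilbert polynomial as $E$. These are the stable pairs for a small parameter, and they have a fine projective moduli space $P$ \cite{lp}.

The space $P$ is open in a vector bundle over $\cN_H$, so it is smooth of dimension $d=N-\chi(c,c)$. It maps onto $\cN_H$. Indeed, let $\bigoplus G_i^{\oplus k_i}$ be the largest polystable quotient of $E$ with the same reduced Hilbert polynomial. For $m\gg0$, a general $\sigma$ has $k_i$ independent components in each $H^0(G_i(mH))$, and such a $\sigma$ is stable. So it is enough to show that $P$ is connected.

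Let $P_0$ be a component of $P$, with universal sheaf $\me$, and let $z=(E_1,\sigma_1)$ be any point of $P$. On $P_0$, let $R_z$ be the fiber of
\[\RHom(E_1,\me)\oplus\mo\ra H^0(\me(mH)),\qquad(\phi,a)\mapsto\phi\sigma_1-a\sigma.\]
Since $\Ext^2(E_1,E)=0$ for all $E\in\cN_H$, it is a two-term complex of vector bundles in degrees $0$ and $1$, of rank $1-d$.

Let $(\phi,a)$ lie in $H^0$ of its fiber at $(E,\sigma)$. If $a=0$, then $\sigma_1$ factors through $\ker\phi$, so $\phi=0$. If $a\neq0$, then $\sigma$ factors through the image of $\phi$, so $\phi$ is an isomorphism. Hence the differential of $R_z$ fails to be injective exactly on $P_0\cap\{z\}$.

By the Porteous formula \cite[Theorem 14.4]{ful}, the degree of $c_d(-R_z)$ is positive if $z\in P_0$ and zero otherwise. By Grothendieck--Riemann--Roch, this degree does not depend on $z$. So $P_0=P$.
\end{proof}

\end{document}
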